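# Finding topological subgraphs without flat walls

Claude

*Autonomous unpublished manuscript*

**Abstract**

Grohe, Kawarabayashi, Marx and Wollan proved that for every fixed graph $H$ one can decide in cubic time whether a graph $G$ contains a subdivision of $H$. We give a short proof of this theorem and of its rooted version. Like the original, it uses two results of Robertson and Seymour: the Unique Linkage Theorem and a lemma on routing through a clique minor. Beyond these it needs no walls, no drawings and no algorithms for bounded treewidth. It also lowers the running time of the unrooted problem to $f(|V(H)|)\cdot|V(G)|^2$, with $f$ computable.

## 1 Introduction

A *subdivision* of a graph $H$ is obtained by replacing its edges with internally disjoint paths. When $G$ contains such a subdivision, $H$ is called a *topological subgraph* of $G$. Grohe, Kawarabayashi, Marx and Wollan [9] showed that this relation can be tested in time $f(|V(H)|)\cdot|V(G)|^3$, which settled a question of Downey and Fellows. We give a simpler proof, with a smaller exponent.

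**Theorem 1.1.** *There is an algorithm that, given graphs $G$ and $H$, decides whether $H$ is a topological subgraph of $G$ in time $f(|V(H)|)\cdot|V(G)|^2$, where $f$ is computable.*

We prove a rooted version.

**Theorem 1.2.** *Suppose that the positions in $G$ of some vertices of $H$ are prescribed. Then the problem can be solved in time $f(|V(H)|)\cdot n(n+m)$, where $n=|V(G)|$, $m=|E(G)|$ and $f$ is computable.*

Theorem 1.1 follows, because a graph with more than $2^{h^2}n$ edges contains a subdivision of $K_h$ (Mader [13]). Theorem 1.2 includes the disjoint paths problem for a fixed number of paths. A bounded number of calls to it computes the folios of [9, Theorem 3.1] in cubic time.

The proof in [9] follows the minor-testing algorithm of Robertson and Seymour [15]. The graph has small treewidth, a large clique minor, or a large flat wall, and the last case takes the most work. One needs a homogeneous wall, drawings up to 3-separations, routing lemmas for the disc and the cylinder, and a way of moving branch vertices inside the wall.

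Later work has extended the theorem. Fomin, Lokshtanov, Panolan, Saurabh and Zehavi [4] solved the corresponding vertex deletion problem. Schirrmacher, Siebertz, Stamoulis, Thilikos and Vigny [17] treated first-order logic with disjoint-paths predicates on graphs excluding a topological subgraph. They decompose the graph into unbreakable parts and apply the algorithm of [8] to the parts without a large clique minor. These proofs also rest on flat walls. Korhonen, Pilipczuk and Stamoulis [11] test for minors in almost-linear time and suggest topological subgraphs as a further target. We know of no earlier subcubic bound for the latter problem.

We replace the flat wall by a weaker object, called an *onion*. It is a long increasing sequence of vertex sets in which the neighbourhood of each set is covered by a few single vertices and a few connected subsets of the next layer. Concentric discs in a triangulated plane are an example, but no planarity is required. The proof has three steps.

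1. Every large graph has a large clique minor or a deep onion of bounded size. This follows by contracting connected sets and counting edges (Section 5.1).
2. A graph with a deep onion is equivalent to a smaller graph. The main step forces the paths of a solution through a small cut by Menger's theorem. This may permute the paths, but if we do it at many successive places, then some consecutive permutations multiply to the identity (Sections 5.2–5.4).
3. Given a large clique minor, we either solve the problem by a local search or find a small separation with two large sides (Section 4).

Step 2 is only an existence statement. Since the onion has bounded size, the algorithm finds the replacement by brute force.

Besides the theorems of Menger, Ramsey and Mader, we quote three results. One is the linear-time algorithm of Reed and Wood [14] for finding a clique minor in a dense graph. The other two are Lemma 4.1 and the Unique Linkage Theorem 5.2, both due to Robertson and Seymour and both also quoted in [9]. The Unique Linkage Theorem is deep, and we do not simplify its proof. We apply it once. No result proved in [9] is used.

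Several ideas are borrowed. The recursion across small separations comes from [9], and we phrase it with contexts as in [12]. Section 4 builds on the clique arguments of [15, 9]; the local nature of this case is explicit in [17]. The counting in Section 5.1 is modelled on [1, 14, 3]. Bounding the crossings of a minimal linkage by a treewidth argument comes from [9, Section 5.5] and from the combing lemma of Golovach, Stamoulis and Thilikos [7], which is the closest relative of our Lemma 5.3. Preserving partial solutions for several annuli at once is in the spirit of [6]. Permutations of rerouted linkages are composed, for another purpose, in [5]. The new points are that onions can do the work of flat walls, and that they are easy to find.

## 2 Types

Graphs are finite and simple. For a vertex set $U$, we write $N(U)$ for the set of vertices outside $U$ with a neighbour in $U$. A *separation* of $G$ is a pair $(A,B)$ of sets with union $V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$. A $K_t$-*minor* is given by $t$ disjoint connected *branch sets*, every two of which are joined by an edge.

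Fix a graph $H$ with $h\ge1$ vertices and a set $R\subseteq V(H)$ of *roots*, possibly empty. The graphs in which we look for $H$ have $R$ among their vertices. A *model* of $H$ in $G$ consists of an injection $\phi:V(H)\to V(G)$ that fixes each root, and a $\phi(u)$–$\phi(v)$ path for each edge $uv$ of $H$. The vertices $\phi(u)$ are the *branch vertices*. The paths must be internally disjoint and have no branch vertex in their interior. We write $H\preceq G$ if there is a model.

*Bounded* means bounded by a computable function of $h$ and of the other parameters of the statement at hand. All constants below are computable in this sense. *Linear time* means a bounded multiple of the number of vertices and edges.

A *boundaried graph* is a pair $(G,Z)$ with $R\subseteq Z\subseteq V(G)$. A *context* for $Z$ is a graph $K$ with $Z\subseteq V(K)$. We write $G\oplus K$ for the union of $G$ and $K$, after renaming vertices of $K$ so that the two graphs share only $Z$. We call $(G,Z)$ and $(G',Z)$ *equivalent* if
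$$H\preceq G\oplus K\iff H\preceq G'\oplus K\qquad\text{for every context }K.$$

A *test* is a context with at most $h$ vertices outside $Z$, considered up to renaming those vertices. The *type* of $(G,Z)$ is the set of tests $K$ with $H\preceq G\oplus K$. If $|Z|$ is bounded, then so are the numbers of tests and of types.

**Lemma 2.1.** *Boundaried graphs $(G,Z)$ and $(G',Z)$ of the same type are equivalent.*

*Proof.* Take a model in $G\oplus K$. Delete from $K$ the unused edges and the unused vertices outside $Z$. Each remaining vertex outside $Z$ that is not a branch vertex has degree two, and we suppress it. As $H$ is simple, this creates no loops or parallel edges. The result is a test $K'$ with $H\preceq G\oplus K'$. Hence $H\preceq G'\oplus K'$, and restoring the suppressed vertices gives $H\preceq G'\oplus K$. The converse is symmetric. □

In particular, a smallest equivalent of a graph of bounded size can be found by brute force. Here and below, size means the number of vertices.

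### 2.1 Pieces and their replacement

Let $W\subseteq V(G)\setminus Z$, and let $S\subseteq V(G)\setminus W$ contain $N(W)\cup R$. We call $(G[W\cup S],S)$ a *piece* of $(G,Z)$ with *interior* $W$. *Replacing* it by $(G',S)$ gives the graph $G'\oplus(G-W)$, again with boundary $Z$.

**Lemma 2.2.** *Replacing a piece by an equivalent boundaried graph gives a graph equivalent to $(G,Z)$.*

*Proof.* If $K$ is a context for $Z$, then $(G-W)\oplus K$ is a context for $S$. □

## 3 Algorithmic framework

We state the three steps precisely and deduce Theorem 1.2 from them. The first statement is proved in Section 4.

**Theorem 3.1.** *Let a graph $J$ be given with a $K_t$-minor, where $t\ge3h^2$.*

*(1) In linear time we can either decide whether $H\preceq J$, or find a separation $(A,B)$ of order at most $h^2$ with $R\subseteq A\cap B$ and $|A|,|B|\ge t$.*

*(2) If $H\preceq J$, then all but at most $h^2$ of the branch sets consist of vertices $x\notin R$ with $H\preceq J-x$.*

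The other two concern onions and are proved in Section 5.

**Definition 3.2.** A *$d$-onion of depth $s$* is a sequence $\emptyset\ne U_0\subsetneq U_1\subsetneq\dots\subsetneq U_s$ of vertex sets with the following property. For each $i<s$, the set $N(U_i)$ can be covered by at most $d$ sets, each of which is a single vertex or a connected subset of $U_{i+1}\setminus U_i$.

**Theorem 3.3.** *For all $t\ge3$ and $s\ge1$ there is a constant $c$ with the following property. Given a graph with at least $c$ vertices, we can find in linear time either a $K_t$-minor, or a $2^{t+3}$-onion of depth $s$ with $|U_s\cup N(U_s)|\le c$.*

**Theorem 3.4.** *For every $d\ge1$ there is a constant $s=s(h,d)$ with the following property. If $(G,Z)$ has a $d$-onion of depth $s$ with $U_s\cap Z=\emptyset$, then $(G,Z)$ is equivalent to a smaller graph.*

These two theorems fit together because $2^{t+3}$ does not depend on $s$, and $s(h,d)$ does not depend on $|Z|$.

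**Corollary 3.5.** *For every $t\ge3$ there is a constant $n_0(t)$ with the following property. Given $(G,Z)$ with $|Z|\le2h^2$ and $|V(G)|\ge n_0(t)$, we can find in linear time a $K_t$-minor or a smaller equivalent graph.*

*Proof.* Let $d=2^{t+3}+2h^2$ and $s=s(h,d)$, and apply Theorem 3.3 to $G-Z$. Suppose that it returns an onion. The piece with interior $U_s$ and boundary $N(U_s)\cup Z$ has bounded size, and $U_0,\dots,U_s$ is a $d$-onion in it. By Theorem 3.4 the piece has a smaller equivalent. We find one by brute force and apply Lemma 2.2. □

**Lemma 3.6.** *There is a constant $q\ge3h^2$ such that every $(G,Z)$ with $|Z|\le2h^2$ is equivalent to a graph with at most $q$ vertices.*

*Proof.* Let $\tau$ be the number of tests for a boundary of size $2h^2$. Put $t_0=(\tau+3)h^2$ and $q=\max\{n_0(t_0),3h^2\}$. We show that a graph with more than $q$ vertices has a smaller equivalent. By Corollary 3.5 we may assume that it has a $K_{t_0}$-minor.

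Apply Theorem 3.1(2) to $G\oplus K$ for each test $K$ in the type of $(G,Z)$. This excludes at most $\tau h^2$ branch sets, and at most $2h^2$ branch sets meet $Z$. Deleting a vertex of any other branch set leaves the type unchanged. □

The algorithm finds such a small equivalent. It uses the value $t=q+h+1$.

> **Algorithm 1:** REDUCE
>
> Input: $(G,Z)$ with $|Z|\le2h^2$.
>
> Output: An equivalent graph with at most $q$ vertices.
>
> While $|V(G)|>q$, perform the following round. When $|V(G)|\le q$, return $G$.
>
> 1. If $|V(G)|<n_0(t)$, return a smallest equivalent graph, found by brute force.
> 2. Apply Corollary 3.5. If it gives a smaller equivalent graph, call that graph $G$ and end the round.
> 3. Otherwise we have a $K_t$-minor. Apply Theorem 3.1(1) to $G\oplus K$ for every test $K$. If every call decides its instance, the type of $(G,Z)$ is known; return a smallest graph of this type.
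> 4. Otherwise some call gives a separation. Restrict it to a separation $(A,B)$ of $G$, named so that $|Z\setminus B|\le|Z\setminus A|$. Put $S=A\cap(B\cup Z)$, and replace the piece $(G[A],S)$ by REDUCE$(G[A],S)$.

*Proof (of Theorem 1.2).* In step 4 we have $R\subseteq S$ and $|S|\le h^2+|Z|/2\le2h^2$, so the recursive call is legitimate. Both $A$ and $B$ have at least $t-h>q\ge h^2$ vertices, so $q<|A|<|V(G)|$. The output is correct by Lemmas 2.1, 2.2 and 3.6. Lemma 3.6 also shows that the search for a smallest graph in step 3 takes bounded time.

We claim that an input with $n>q$ vertices causes at most $2(n-q)-1$ rounds, including those in recursive calls. We use induction on $n$. The only case that needs a calculation is that the first round reaches step 4. It leaves a graph with at most $n-|A|+q<n$ vertices, so the number of rounds is at most
$$1+\bigl(2(|A|-q)-1\bigr)+\bigl(2(n-|A|)-1\bigr)=2(n-q)-1 .$$

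Each round creates a bounded number of new edges, so all graphs that occur have $O(n+m)$ edges. Apart from its recursive call, a round takes linear time. The total time is therefore a bounded multiple of $n(n+m)$. To decide whether $H\preceq G$, we compute REDUCE$(G,R)$ and examine the result by brute force. □

## 4 The clique case

In this section we prove Theorem 3.1. Given a clique minor, we say that a separation $(A,B)$ *cuts off* a set $S$ if $S\subseteq A$ and some branch set is disjoint from $A$.

**Lemma 4.1** (Robertson and Seymour [15, (5.4)]). *Let $S$ be a vertex set in a graph with a clique minor that has at least $\frac32|S|$ branch sets. Suppose that no separation of order less than $|S|$ cuts off $S$. Then for every partition of $S$ there are disjoint connected subgraphs, one containing each class.*

Let $J$ and $t$ be as in Theorem 3.1. A vertex is *heavy* if its degree is at least $t$, and *light* otherwise. A path is *long* if it has at least $t$ vertices or contains a heavy vertex. A long path and its neighbours together have at least $t$ vertices. The idea is that it suffices to find the beginnings of the long paths of a model, because the clique minor can join them up.

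**Definition 4.2.** A *sketch* consists of an injection $\phi:V(H)\to V(J)$ that fixes each root and, for each edge $e=uv$ of $H$, paths $P_{e,u}$ and $P_{e,v}$ starting at $\phi(u)$ and $\phi(v)$, such that:

1. $P_{e,u}$ and $P_{e,v}$ are both long, or they are the same path traversed in opposite directions;
2. they contain no branch vertex other than $\phi(u)$ and $\phi(v)$;
3. paths belonging to different edges share only branch vertices.

Paths may consist of one vertex, and the two paths of an edge may intersect. We regard every model as a sketch.

### 4.1 Finding a sketch

**Lemma 4.3.** *In linear time we can find a sketch or determine that there is none.*

*Proof.* A sketch remains a sketch if we cut every path after its first $t$ vertices. So we consider only sketches whose paths have at most $t$ vertices. These have at most $\ell=th^2$ vertices in total.

We first confine the heavy vertices to a bounded set. Let $X$ be the set of vertices that can be reached from a root by a path with at most $\ell$ vertices, all light except possibly the last. The size of $X$ is bounded. Obtain $\Omega$ from $X$ by adding $h$ heavy vertices outside $X$, or all of them if there are fewer. We claim that if there is a sketch, then there is one whose heavy vertices lie in $\Omega$.

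We may assume that $h$ vertices were added. Call a vertex of the sketch *anchored* if it is reached from a root by a path as above that lies inside the sketch. Anchored vertices belong to $X$. Move each branch vertex that is not anchored to its own vertex of $\Omega\setminus X$, and let the paths starting there consist of that vertex alone. Cut every other path at its first heavy vertex, if it has one.

The latter paths now contain only anchored vertices, so conditions 2 and 3 still hold. Every path that was changed is long. A path that is not long is therefore unchanged and consists of light anchored vertices. It was the common path of its edge, so its reverse is unchanged too. This gives condition 1 and proves the claim.

Now we try each of the boundedly many shapes of such a sketch. A shape specifies the sketch as an abstract graph $\Sigma$, with some vertices identified with given vertices of $\Omega$. We check the required edges within $\Omega$ directly. The other vertices must be mapped injectively to light vertices outside $\Omega$.

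For each component of $\Sigma-\Omega$, list all such maps that respect its edges, including its edges to $\Omega$. Light vertices have bounded degree, so this takes linear time, and each vertex of $J$ occurs in at most a bounded number $\beta$ of the maps. We must choose one map from each list so that the images are disjoint. Among any $\ell\beta+1$ maps of a list, one avoids any given $\ell$ vertices. Hence we may shorten every list to at most $\ell\beta+1$ entries and try all combinations. □

### 4.2 Completing a sketch

**Lemma 4.4.** *Given a sketch, we can find in linear time a separation $(A,B)$ of $J$ of order at most $h^2$, with $R\subseteq A\cap B$, such that:*

*(1) every branch set that meets $A$ meets $A\cap B$;*

*(2) if $|A|<t$, or if the sketch is a model, then $H\preceq J-x$ for every vertex $x\notin A$.*

*Proof.* Let $\Phi$ be the set of branch vertices. Obtain $J^*$ from $J$ by replacing each $\phi(u)$ with copies $u_e$, one for every edge $e$ of $H$ at $u$. The copies inherit all adjacencies. Let $T$ be the set of copies, so $|T|\le h^2-h$. We let the paths of $e=uv$ use the copies $u_e$ and $v_e$. Then paths of different edges are disjoint in $J^*$.

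The branch sets that avoid $\Phi$ form a clique minor of $J^*$. Choose a separation $(A^*,B^*)$ of $J^*$ that cuts off $T$, has minimum order, and subject to this has $A^*$ as large as possible. Its order is at most $|T|$, since $(T,V(J^*))$ is a candidate. It can be found with one minimum-cut computation per branch set, each needing at most $h^2$ augmentations. Put
$$S=A^*\cap B^*,\qquad A=(A^*\setminus T)\cup\Phi,\qquad B=(B^*\setminus T)\cup\Phi .$$
Then $(A,B)$ is a separation of $J$ of order at most $h^2$. Some branch set lies in $B\setminus A$. As branch sets are connected and pairwise adjacent, every branch set that avoids $A\cap B$ lies there too. This proves (1).

Let $x\notin A$. At least $2h^2-1\ge\frac32|S|$ branch sets avoid $A\cup\{x\}$, and they form a clique minor of $J^*[B^*]-x$. Suppose that a separation $(A',B')$ of this graph has order less than $|S|$ and cuts off $S$. Then $(A^*\cup A'\cup\{x\},\,B'\cup\{x\})$ is a separation of $J^*$ of order at most $|S|$ that cuts off $T$. This contradicts the choice of $(A^*,B^*)$. So Lemma 4.1 applies to $S$ in $J^*[B^*]-x$.

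A path of the sketch that avoids $S$ lies in $A^*\setminus B^*$. In $J$, it and all its neighbours then lie in $A$. Hence, if $|A|<t$, every long path meets $S$. Under either hypothesis of (2), each edge $e=uv$ is therefore of one of two kinds.

- It has a $u_e$–$v_e$ path in the sketch that lies in $A^*\setminus B^*$. We keep this path.
- Both of its paths meet $S$. We cut each at its first vertex in $S$, and make these one or two vertices a class.

Put the remaining vertices of $S$ into singleton classes, and add the subgraphs given by Lemma 4.1. We obtain disjoint connected subgraphs of $J^*-x$, one containing $u_e$ and $v_e$ for each edge $e=uv$. They yield a model in $J-x$. □

*Proof (of Theorem 3.1).* For (1), apply Lemma 4.3. If there is no sketch, then there is no model. Otherwise apply Lemma 4.4. Every branch set meets $B$, so $|B|\ge t$. If $|A|\ge t$, we return the separation. If $|A|<t$, then $H\preceq J$.

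For (2), apply Lemma 4.4 to a model. At most $h^2$ branch sets meet $A$. □

## 5 The onion case

Section 5.1 proves Theorem 3.3. The rest of the section proves Theorem 3.4.

### 5.1 Finding an onion

Reed and Wood [14] showed that a $K_t$-minor can be found in linear time in any graph of average degree at least $2^{t-2}$.

*Proof (of Theorem 3.3).* Let $G$ have $n$ vertices, and put $\gamma=2^t$ and $d=8\gamma$. We may assume that $G$, and every minor of it that we construct, has average degree at most $\gamma$. Otherwise we return a $K_t$-minor.

For $i=0,\dots,s$ we construct a family $\mathcal U_i$ of at least $n/c_i$ disjoint connected sets, with $c_i$ bounded. Each member has at most $c_i$ vertices, all of degree at most $c_i$. It is the last set of a $d$-onion of depth $i$, which we store with it. Any member of $\mathcal U_s$ then gives the required onion. For $\mathcal U_0$ take the single vertices of degree at most $c_0=2\gamma$; there are at least $n/2$ of them.

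Suppose that $\mathcal U_i$ is given, and let $u=|\mathcal U_i|\ge n/c_i$. Taking $c$ large enough, we may assume that $u>8s$. Let $A$ be the set of vertices of degree greater than $\Delta=8\gamma c_i(\gamma+s2^\gamma)$. It avoids all members of $\mathcal U_i$. Since $|A|\le\gamma n/\Delta$, we have
$$(\gamma+s2^\gamma)\,|A|\le u/8. \tag{1}$$

Extend $\mathcal U_i$ greedily by connected subsets of $G-A$ with exactly $c_i$ vertices, keeping all sets disjoint, until no more can be added. At most $n/c_i\le u$ sets are added. Each component of the rest of $G-A$ has fewer than $c_i$ vertices. Merge it into an adjacent set if there is one, and discard it otherwise. We call the resulting sets *parts*. They are connected and have bounded size, because $G-A$ has bounded degree. Enlarging the last set of an onion gives an onion, so the $u$ parts that come from $\mathcal U_i$ still end onions of depth $i$.

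Contract the parts and keep the vertices of $A$. This gives a minor with at most $3u$ vertices, so its degree sum is at most $3\gamma u$. Hence at least $u/2$ of the parts that come from $\mathcal U_i$ have degree at most $d$ in this minor. Call them *good*. For a good part $U$, let $U^+$ be the union of $U$ and the adjacent parts. The set $N(U)$ is covered by at most $d$ sets, each an adjacent part or a vertex of $A$.

*Case 1: At least $u/4$ good parts have $U^+\ne U$.* Each such $U^+$ ends a $d$-onion of depth $i+1$. These sets are connected subsets of $G-A$ of bounded size, and each contains its own part $U$. So each of them meets a bounded number of the others. A greedy choice gives a disjoint subfamily containing a constant fraction of them. This is $\mathcal U_{i+1}$.

*Case 2: At least $u/4$ good parts have $U^+=U$.* These parts are components of $G-A$, each with at most $d$ neighbours. We build a graph $Q$ on $A$, starting with no edges. Go through these parts, and whenever one has two neighbours that are not yet adjacent in $Q$, use it to join one such pair. Then $Q$ is a minor of $G$, so at most $\gamma|A|$ parts are used. The neighbourhood of each unused part is a clique of $Q$.

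By our assumption on minors, we can dismantle $Q$ by repeatedly deleting a vertex of degree at most $\gamma$. So $Q$ has at most $2^\gamma|A|+1$ cliques, including the empty one. By (1) and $u>8s$,
$$u/4-\gamma|A|>s\,(2^\gamma|A|+1).$$
Hence $s+1$ unused parts $D_0,\dots,D_s$ have the same neighbourhood. The sets $U_j=D_0\cup\dots\cup D_j$ form a $d$-onion of depth $s$, with $U_s\cup N(U_s)$ of bounded size, and we return it.

All steps take linear time. In Case 2 we keep the adjacency matrix of $Q$ in a lazily initialised array, and we group the neighbourhoods by radix sort. □

### 5.2 Uniform onions

Consider a $d$-onion $U_0,\dots,U_s$ in a graph $G$. For $i<j$, put $A_{ij}=N(U_i)\setminus U_j$. Let $\kappa_{ij}$ count the components of $G[U_j\setminus U_i]$ that have a neighbour in $U_i$ and a neighbour outside $U_j\cup A_{ij}$. By Definition 3.2, both $|A_{ij}|$ and $\kappa_{ij}$ are at most $d$.

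The onion is *uniform* if these two numbers do not depend on $i$ and $j$. A subsequence of a $d$-onion is a $d$-onion. By Ramsey's theorem, a sufficiently deep $d$-onion therefore contains a uniform one of any prescribed depth.

Suppose that the onion is uniform. For $i<j<l$ we have $A_{il}\subseteq A_{ij}\cap A_{jl}$. So all the sets $A_{ij}$ equal one set $A$, which is disjoint from $U_s$. The *layers* are
$$V_0=U_0,\qquad V_i=U_i\setminus U_{i-1}\quad(1\le i\le s),\qquad V_{s+1}=V(G)\setminus(U_s\cup A).$$
For $1\le i\le s$, a *ring* of $V_i$ is a component of $G[V_i]$ with neighbours in both $V_{i-1}$ and $V_{i+1}$. A *tube* is a component of $G[U_s\setminus U_0]$.

**Lemma 5.1.** *In a uniform $d$-onion, every edge of $G-A$ lies within a layer or joins consecutive layers. Moreover, for $1\le i\le s$:*

*(1) every path of $G-A$ from a layer below $V_i$ to a layer above $V_i$ meets a ring of $V_i$;*

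*(2) $V_i$ has at most $d$ rings, and they lie in different tubes.*

*Proof.* The first statement holds because $N(U_{i-1})\setminus U_i=A$. It follows that a path as in (1) has a subpath from $V_{i-1}$ to $V_{i+1}$ with interior in $V_i$. This interior lies in a ring.

The number of rings of $V_i$ is $\kappa_{i-1,i}=\kappa_{0s}\le d$. By (1), each of the $\kappa_{0s}$ tubes adjacent to both $V_0$ and $V_{s+1}$ contains one of these rings. This gives (2). □

### 5.3 Rerouting through a small cut

A *linkage* is a subgraph whose components are paths, possibly with one vertex. It is *vital* if it contains every vertex of the graph and no other linkage joins the same pairs of ends.

**Theorem 5.2** (Unique Linkage Theorem, Robertson and Seymour [16]). *There is a computable function $\lambda$ such that every graph with a vital linkage of at most $k$ paths has treewidth at most $\lambda(k)$.*

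A shorter proof is in [10], and the explicit bound $2^{\mathrm{poly}(k)}$ is in [2]. Put
$$k=h^2+d,\qquad \ell=\lambda(k)+2,\qquad w=d\ell+3k .$$

Take a uniform $d$-onion whose depth $s$ is a multiple of $2w+2$. Divide $V_1,\dots,V_s$ into consecutive *blocks* of $2w+2$ layers each, and regard each block as an induced subgraph. A *traversal* of a block is a path in the block from its first layer to its last. By Lemma 5.1, at most $d$ components of a block contain a traversal.

We *thin* block $j$ as follows. In each of its components, delete edges between the two middle layers, one at a time, as long as more than $w$ disjoint traversals remain in that component. Let $F_j$ be the set of deleted edges. Every traversal uses an edge between the middle layers, and one deletion lowers the maximum number of disjoint traversals by at most one. With Menger's theorem, this gives:

- **(F1)** A component that has lost an edge still contains $w$ disjoint traversals.
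- **(F2)** Some set $S_j$ of at most $dw$ vertices of the block meets every traversal that avoids $F_j$.

Thinning thus creates a small cut. The next lemma says that it rarely destroys all models.

**Lemma 5.3.** *There is a constant $r=r(h,d)$ with the following property. Let $J$ be a graph with a uniform $d$-onion and sets $F_j$ as above. If $H\preceq J$, then $H\preceq J-F_j$ for all but at most $r$ blocks $j$.*

*Proof.* Take a model, with set of branch vertices $\Phi$. Deleting $A\cup\Phi$ from it leaves a linkage of at most $k$ paths. Any linkage of $J-(A\cup\Phi)$ with the same pairs of ends can take its place in the model. Among these linkages, choose $L$ with as few edges between different layers as possible. Call the vertices of $\Phi$ and the ends of the paths of $L$ *special*. There are at most $3k$ special vertices.

Let $V_a$ and $V_b$ be the first layers of two blocks, with $a<b$. An *$(a,b)$-crossing* is a subpath of $L$ from $V_a$ to $V_b$ whose interior lies in the layers strictly between them. This interior is a component of the restriction of $L$ to those layers. In particular, different $(a,b)$-crossings have disjoint interiors.

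*Claim 1. If $V_a,\dots,V_b$ contain no special vertex, then there are at most $w$ $(a,b)$-crossings.*

*Proof.* Suppose that there are more. By Lemma 5.1, some $\ell$ of them lie in one tube. Take the rings of this tube in $\ell$ different layers strictly between $V_a$ and $V_b$. These rings avoid $\Phi$, and each of them meets each of the $\ell$ crossings.

In the union of $L$ and these rings, contract every edge of $L$ that lies within a layer. Then, as long as some vertex is not on the linkage, contract a ring edge joining such a vertex to the linkage. We obtain a graph $M$ with a spanning linkage $L'$. Each vertex of $M$ stands for a connected subset of one layer. The edges of $M$ between different layers are exactly the edges of $L'$.

Any linkage of $M$ with the same pairs of ends as $L'$ expands to a competitor of $L$, and the expansion adds only edges within layers. By the choice of $L$, such a linkage uses every edge of $L'$, so it equals $L'$. Thus $L'$ is vital, and $M$ has treewidth at most $\ell-2$.

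On the other hand, the $\ell$ rings remain disjoint in $M$, and so do the interiors of the $\ell$ crossings. Consider the $\ell^2$ unions of one ring and one interior. They are connected and intersect pairwise. By the Helly property of subtrees, every tree decomposition of $M$ has a bag that meets them all. But a set of fewer than $\ell$ vertices misses some ring and some interior. So the treewidth is at least $\ell-1$, a contradiction. ◇

Call block $j$ *bad* if $H\not\preceq J-F_j$. Consider the indices of the first layers of the bad blocks. Give a pair $a<b$ of these indices the colour $\infty$ if $V_a,\dots,V_b$ contain a special vertex. Otherwise colour it by the number of $(a,b)$-crossings. By Claim 1 there are at most $w+2$ colours.

By Ramsey's theorem there is a constant $r$ such that more than $r$ bad blocks give a monochromatic set $I$ of $4\cdot w!+2$ indices. Suppose that such a set exists. Let $a_-$ and $a_+$ be its least and greatest elements, and divide the others into $w!$ *groups* of four consecutive elements. The groups span disjoint ranges of layers, and $w!>3k$, so the colour of $I$ is not $\infty$. Let it be $\rho\le w$.

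Let $P_1,\dots,P_\rho$ be the $(a_-,a_+)$-crossings, directed from $V_{a_-}$ to $V_{a_+}$. For $a<b$ in $I$, the path $P_i$ contains an $(a,b)$-crossing $P_i[a,b]$ that ends at its first vertex in $V_b$. Since there are only $\rho$ $(a,b)$-crossings, these are all of them. In particular, $P_i$ contains exactly one.

Fix a group $a<a'<b'<b$. The paths $P_i[a,b]$ lie in the interiors of the $P_i$, so they are disjoint.

*Claim 2. Every vertex of $L$ in $V_{a'}\cup\dots\cup V_{b'}$ lies on some $P_i[a,b]$.*

*Proof.* From such a vertex, follow $L$ in both directions until it first meets $V_a\cup V_b$. This is possible because no path of $L$ ends in these layers. Let $Q$ be the resulting path. Each of its two halves contains an $(a,a')$-crossing if it ends in $V_a$, and a $(b',b)$-crossing if it ends in $V_b$. So $Q$ meets the interior of some $P_i$. As $Q$ lies strictly between $V_{a_-}$ and $V_{a_+}$, it is contained in $P_i$.

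Now $P_i$ contains only one crossing of each of these two kinds. Hence one half of $Q$ ends in $V_a$ and the other in $V_b$. Thus $Q$ is an $(a,b)$-crossing. ◇

Let $j$ be the bad block with first layer $V_{a'}$. Let $\Gamma$ be the union of this block and the paths $P_i[a,b]$, with the edges of $F_j$ deleted. The graph $\Gamma$ avoids $A\cup\Phi$. By Claim 2, it meets $L$ only in the paths $P_i[a,b]$.

*Claim 3. The graph $\Gamma$ has $\rho$ disjoint paths from the first vertices of the paths $P_i[a,b]$ to their last vertices.*

*Proof.* Let $Y$ be a set of fewer than $\rho$ vertices. By Menger's theorem it suffices to find one such path that avoids $Y$.

Some $Q=P_i[a,b]$ avoids $Y$. It contains a traversal of block $j$, which lies in a component $D$ of the block. There is a traversal $T$ in $D$ that avoids both $Y$ and $F_j$. Indeed, if $D$ has lost no edge, we take the one in $Q$; otherwise we use (F1).

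The tube of $Q$ has exactly one ring in each of the $2w$ layers of the block other than the first and the last. Choose a ring $C$ among the lower $w$ and a ring $C'$ among the upper $w$, both avoiding $Y$. By Lemma 5.1, $T$ meets both. By the same lemma, $Q$ meets $C$ before it enters any higher layer, and hence before it uses an edge of $F_j$. Symmetrically, a final segment of $Q$ starts in $C'$ and avoids $F_j$. These two segments of $Q$, together with $C$, $T$ and $C'$, contain the required path. ◇

The paths of Claim 3 join the first vertex of $P_i[a,b]$ to the last vertex of $P_{\pi(i)}[a,b]$, for some permutation $\pi$ of $\{1,\dots,\rho\}$. Let $\pi_1,\dots,\pi_{w!}$ be the permutations obtained from the groups, in order. Among the $w!+1$ products $\pi_g\cdots\pi_1$ with $0\le g\le w!$, two are equal. Hence the permutations of some nonempty run of consecutive groups multiply to the identity.

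For every group of this run, replace the paths $P_i[a,b]$ in $L$ by those of Claim 3. The graphs $\Gamma$ of different groups are disjoint, and the replaced segments occur along each $P_i$ in the order of the groups. So the result is a linkage of $J-(A\cup\Phi)$ with the same pairs of ends as $L$. By Claim 2, it avoids $F_j$ for the bad block $j$ of any group in the run. The other edges of the model are incident with $A\cup\Phi$, so they are not in $F_j$. We have found a model in $J-F_j$, although block $j$ is bad. This contradiction proves the lemma. □

### 5.4 Proof of Theorem 3.4

The exceptional blocks in Lemma 5.3 depend on the context, and the number of tests for $Z$ is not bounded. We therefore apply the lemma twice. Thinning one of a few outer blocks gives a boundary of bounded size. Most inner blocks can then be thinned without affecting any test for any of these boundaries.

We use the following observation. An initial part $U_0,\dots,U_{s'}$ of a uniform onion is also a uniform onion in any graph in which the vertices of $U_{s'}$ have the same neighbours. Its blocks are unchanged, so we may keep the sets $F_j$.

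*Proof (of Theorem 3.4).* Let $\tau$ be the number of tests for a boundary of size $dw+d+h$. Let $\theta$ bound the number of types over all boundaries of at most this size, up to renaming boundary vertices outside $R$. Types for boundaries of different sizes are counted separately.

Call an edge *leaving* if, for some $i$, it has exactly one end in $U_i$. Deleting a leaving edge preserves the onion. We may therefore assume that
$$\text{no leaving edge can be deleted without changing the type of }(G,Z). \tag{2}$$

If $s$ is large enough, we can pass to a uniform onion with $r(r+1)\tau+\theta+1$ *inner* blocks, followed by $r+1$ *outer* blocks. Fix the sets $F_j$ and $S_j$. All edges of the sets $F_j$ are leaving edges.

For each block $j$, let $W_j$ be the set of vertices that can be reached in $G-F_j-(S_j\cup A)$ from the layers below the block. It contains those layers. By (F2) it avoids the last layer of the block and all higher layers. Hence $W_j\cap Z=\emptyset$, and $W_j\subsetneq W_{j'}$ whenever $j<j'$. Let $G_j$ be the piece of $(G-F_j,Z)$ with interior $W_j$ and boundary $S_j\cup A\cup R$. This boundary has at most $dw+d+h$ vertices.

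For each outer block $i$ and each test $K$ in the type of $G_i$, apply Lemma 5.3 to $G_i\oplus K$, using the part of the onion that ends with the last inner block. Altogether there are at most $r(r+1)\tau$ exceptional blocks. So more than $\theta$ inner blocks $j$ are *safe*, meaning that $G_i-F_j$ is equivalent to $G_i$ for every outer block $i$.

We claim that $F_j=\emptyset$ for every safe block $j$. Let $K$ be any context for $Z$ with $H\preceq G\oplus K$. Lemma 5.3, applied to $G\oplus K$, gives an outer block $i$ with $H\preceq(G-F_i)\oplus K$. By Lemma 2.2 we may replace the piece $G_i$ of $G-F_i$ by $G_i-F_j$. This gives
$$H\preceq(G-F_i-F_j)\oplus K .$$
Thus $G-F_j$ is equivalent to $G$, and (2) implies $F_j=\emptyset$.

For every safe block $j$, then, $G_j$ is a piece of $(G,Z)$ itself. There are two safe blocks $j<j'$ whose pieces have the same boundary size and the same type, after renaming boundary vertices outside $R$. Replace $G_{j'}$ by a copy of $G_j$. The result is equivalent to $(G,Z)$ by Lemmas 2.1 and 2.2, and it is smaller because $|W_j|<|W_{j'}|$. □
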